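\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ad}{\operatorname{Ad}}

\newcounter{claimcounter}
\newenvironment{claim}{\par\smallskip\noindent\refstepcounter{claimcounter}%
\underline{Claim \theclaimcounter:}}{\par}
\newenvironment{claimproof}{\par\smallskip\noindent
\emph{Proof of Claim \theclaimcounter.}}{\par\smallskip}

\newtheoremstyle{sc}{3pt}{3pt}{\itshape}{}{\scshape}{.}{.5em}{}
\newtheoremstyle{scdef}{3pt}{3pt}{}{}{\scshape}{.}{.5em}{}
\theoremstyle{sc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
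\theoremstyle{scdef}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[One strongly outer action on $\Z$]{Torsion-free amenable groups have one strongly outer action on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use covariant order zero relations to show that a countable, torsion-free, amenable group has exactly one strongly outer action, up to cocycle conjugacy, on the Jiang--Su algebra $\Z$ and on every other finite strongly self-absorbing $\cs$-algebra. This completes the proof of a conjecture of Szab\'o. The algebra is not assumed to satisfy the UCT.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Ocneanu \cite{Oc}, a countable amenable group has only one outer action on the hyperfinite $\mathrm{II}_1$ factor $\R$, up to cocycle conjugacy. Here, actions $\alpha$ and $\beta$ of $G$ are \emph{cocycle conjugate}, written $\alpha\simeq\beta$, if there are an isomorphism $\Psi$ and unitaries $w_g$ with $w_{gh}=w_g\beta_g(w_h)$ and $\Psi\circ\alpha_g\circ\Psi^{-1}=\Ad w_g\circ\beta_g$. Among $\cs$-algebras, the natural candidates for such a theorem are the strongly self-absorbing algebras of \cite{TW}, the smallest of which is the Jiang--Su algebra $\Z$ (see \cite{Wi}). Each of them is either purely infinite, or finite with a unique tracial state. An action on an algebra with a unique tracial state is \emph{strongly outer} if every $g\ne1$ acts by an outer automorphism on the weak closure in the tracial representation. In the purely infinite case, the term just means pointwise outer.

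Torsion in the group gives rise to $K$-theoretic invariants of an action, and uniqueness on $\Z$ fails for every nonamenable group \cite{GL}. Szab\'o conjectured in \cite{Sz19} that nothing else can go wrong: a countable, torsion-free, amenable group should have a unique strongly outer action on each strongly self-absorbing $\cs$-algebra. The purely infinite case was settled by Gabe and Szab\'o \cite{GS}. On the finite side, Kishimoto \cite{Ks} and Matui \cite{Ma} treated $\mathbb Z$ and $\mathbb Z^d$ acting on UHF algebras of infinite type. For actions on $\Z$, Sato \cite{Sa10} treated $\mathbb Z$, and Matui and Sato \cite{MS1,MS2} treated $\mathbb Z^2$ and the Klein bottle group. The most general result known to us is that of \cite{Sz19}, which covers the groups obtained from the trivial group by countable directed unions and extensions by $\mathbb Z$. Every nontrivial finitely generated group in that class maps onto $\mathbb Z$, so the class omits even some crystallographic groups, such as the Hantzsche--Wendt group. There has also been much progress on absorption of the \emph{trivial} action on $\Z$ (see \cite{Sa19,Sz21} and the recent preprints \cite{OA,Ga}), but this does not compare two different strongly outer actions.

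Theorem~\ref{main} of this article proves the finite case of the conjecture for all countable, torsion-free, amenable groups. It also shows that a strongly outer action of such a group on a unital, separable, simple, nuclear, monotracial $\D$-stable algebra absorbs every action on $\D$, where $\D$ is finite and strongly self-absorbing. Both statements follow from an existence and uniqueness theorem for equivariant embeddings of $\D$ (Theorem~\ref{embedding}).

The relations we use have the same form as those by which Jacelon and Winter \cite{JW}, building on \cite{RW}, present $\Z$ by generators and relations. They construct a $^*$-homomorphism from an order zero map, together with an element that transports the defect of this map underneath a corner. Data of this kind can be made equivariant. We replace the transporting element by a family of elements permuted freely by the group. Such a family lets us apply the Baum--Connes theorem of Higson and Kasparov \cite{HK} to the $K$-theory of certain fixed point algebras, and the same relations then turn $K$-theory classes into projections and partial isometries.

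Several ideas are borrowed. The division of the problem into a von Neumann algebraic part and a $KK$-theoretic part, along the trace-kernel extension, is Schafhauser's \cite{Sch} (see also \cite{CGSTW}). The relations are solved using property (SI) of Matui and Sato \cite{MS0}, whose equivariant versions are developed in \cite{MS2,Sa19,Sz21}. The freely permuted family is a finite counterpart of the isometric shift-absorption of \cite{GS}, where \cite{HK} is likewise the source of uniqueness. The final intertwining argument comes from \cite{Sz18}.

Section~\ref{prelim} fixes notation and recalls what we need about ultrapowers. The covariant relations are solved in Section~\ref{relations} (Proposition~\ref{covariant}), and the $K$-theory computation occupies Section~\ref{ktheory} (Theorem~\ref{whitehead}). Section~\ref{actions} contains the results on embeddings and actions, and Section~\ref{outlook} raises two further questions.

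\section{Preliminaries}\label{prelim}

Throughout, $G$ is a countable, discrete, amenable group, and $C^G$ denotes the fixed point algebra of a $G$-$\cs$-algebra $C$. We write $C_\infty=\ell^\infty(\N,C)/c_0(\N,C)$, and $C_\omega$ for the ultrapower along a fixed free ultrafilter. Both contain $C$ as the constant sequences. An element $e$ is a \emph{unit for} a set $T$ if $ex=x=xe$ for all $x\in T$.

We fix a finite strongly self-absorbing $\cs$-algebra $\D$. It is simple, nuclear, monotracial and $\Z$-stable \cite{TW,Wi}. By \cite[Proposition 1.13]{TW} and the $K_1$-injectivity of $\D$ (see \cite{Wi}), there are unitaries $y_n\in\D\otimes\D$, each homotopic to $1$, with
\begin{equation}\label{flip}
y_n^*(a\otimes1)y_n\to1\otimes a\qquad(a\in\D).
\end{equation}

A completely positive contractive (c.p.c.) map $\psi$ on a unital algebra $C$ has \emph{order zero} if it preserves orthogonality. Such maps satisfy $\psi(a)\psi(b)=\psi(1)\psi(ab)$, and they correspond to $^*$-homomorphisms on $C_0(0,1]\otimes C$ via $t\otimes a\mapsto\psi(a)$ (see \cite{WZ}). We call $1-\psi(1)$ the \emph{defect} of $\psi$. The building blocks $Z_{n,n+1}$ of $\Z$ are presented in \cite{RW,JW} by a c.p.c.\ order zero map $\varphi$ on $M_n$ and an element $s$ satisfying
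\begin{equation}\label{defect}
s^*s=e,\qquad fs=s,
\end{equation}
where $e=1-\varphi(1)$ and $f=\varphi(e_{11})$. We will use (\ref{defect}) for many other pairs of positive contractions $e$ and $f$.

The following data are fixed until the end of the proof of Theorem~\ref{embedding}:
\begin{enumerate}[(i)]
\item a unital, separable, simple, nuclear $\cs$-algebra $B\cong B\otimes\D$ with a unique tracial state $\tau$;
\item a strongly outer action $\beta$ of $G$ on $B$;
\item a $\beta$-invariant subalgebra $A\subset B$, containing $1_B$, which is simple, nuclear and monotracial. We allow $A=\C1$.
\end{enumerate}
We also write $\tau$ and $\beta$ for the induced traces and actions. The weak closure of $B$ is $\R$ by \cite{Co}, and there is an equivariant surjection $B_\omega\to\R^\omega$, $x\mapsto\bar x$, with kernel $J_B=\{x\mid\tau(x^*x)=0\}$ (see \cite{KR}). Put
\[
M=B_\omega\cap A',\qquad J=M\cap J_B,\qquad \bar M=\R^\omega\cap A'.
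\]
Replacing $B$ by $M_N(B)$ and $A$ by $1_N\otimes A$ preserves the hypotheses and replaces $M$ by $M_N(M)$. Everything we prove therefore applies to matrix amplifications. Since $B\cong B\otimes\D^{\otimes\infty}$, every separable subset of $B_\omega$ commutes with a unital copy of $\D$ in $B_\omega$.

We use Kirchberg's \emph{$\epsilon$-test} \cite[Lemma A.1]{Ki} in the following form. Consider countably many variables $x_j$, each ranging over a ball of $B_\omega$, and countably many conditions $\|P\|\le c$ or $\|P\|_2\le c$. Here $P$ is a $^*$-polynomial in the $\beta_g(x_j)$ with coefficients in $B_\omega$. If each finite set of conditions can be met up to an arbitrarily small error, then all of them can be met exactly. The same holds in $\R^\omega$ for conditions of the second kind. The next two lemmas are standard consequences (compare \cite{Ki,KR,Sz21}).

\begin{lemma}\label{reindex}
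For every separable, invariant $\cs$-subalgebra $C\subset M_\infty$ there is an equivariant $^*$-homomorphism $\Lambda:C\to M$ which fixes $C\cap M$ pointwise and maps $C\cap J_\infty$ into $J$.
\end{lemma}

\begin{proof}
Choose a countable, invariant, dense $\mathbb Q[i]$-$^*$-subalgebra of $C$ that meets $C\cap M$ and $C\cap J_\infty$ in dense subsets. For $c$ in this subalgebra, regard $\Lambda(c)$ as a variable of norm at most $\|c\|$. The required properties amount to countably many conditions. Any finitely many of them are approximately met by taking a late enough term of a representing sequence for each $c$. Apply the $\epsilon$-test and extend by continuity.
\end{proof}

\begin{lemma}\label{units}
Let $k\in M^G$ be a positive contraction and let $H=\{x\in J\mid kx=x=xk\}$. If $S\subset M\cap\{k\}'$ and $T\subset H$ are separable, then there is a positive contraction $e\in H^G\cap S'$ which is a unit for $T$.
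\end{lemma}

\begin{proof}
We may assume that $S$ is invariant. Its elements multiply $H$ into itself, so $H$ has an approximate unit that is quasicentral for $S$. Averaging over a F{\o}lner set preserves these properties and makes the approximate unit almost invariant. Apply the $\epsilon$-test.
\end{proof}

Take $A=\C1$ and $k=1$ in Lemma~\ref{units}. We see that for each separable, invariant $\cs$-subalgebra $C\subset B_\omega$ there is an invariant positive contraction $e_C\in J_B\cap C'$ with
\begin{equation}\label{cut}
(1-e_C)c=0\qquad(c\in C\cap J_B).
\end{equation}

\begin{lemma}\label{ocneanu}
Let $\delta$ be any action of $G$ on $\R$, and let $S\subset\R^\omega$ be separable. Then there is a unital, equivariant embedding $\theta:(\R,\delta)\to(\R^\omega\cap S',\beta)$. It satisfies $\tau(\theta(a)x)=\tau(a)\tau(x)$ for $a\in\R$ and $x\in S$.
\end{lemma}

\begin{proof}
The action $\beta\otimes\delta^{\otimes\infty}$ on $\R\mathbin{\bar\otimes}\R^{\bar\otimes\infty}$ is outer, so it is cocycle conjugate to $\beta$ by \cite{Oc}. The tensor factors therefore give embeddings $\theta_n:\R\to\R$ which are asymptotically central in $\|\cdot\|_2$. They asymptotically commute with the cocycle, so they are also asymptotically equivariant. A sufficiently fast subsequence defines $\theta$. The last assertion follows from uniqueness of the trace on $\R$.
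\end{proof}

One action $\delta$ will be especially useful. Let $G$ act on $X=G\times\N$ by left translation, and let $\delta$ be the shift on $\R^{\bar\otimes X}$. This algebra contains independent random variables $t_x$ ($x\in X$), uniformly distributed on $[0,1]$, with $\delta_g(t_x)=t_{gx}$. For a finite set $\Phi\subset X$ and $x\in\Phi$, let $r^\Phi_x$ be the indicator of the event $t_x=\min_{y\in\Phi}t_y$. These are commuting nonzero projections, and
\begin{equation}\label{min}
\sum_{x\in\Phi}r^\Phi_x=1,\qquad \delta_g(r^\Phi_x)=r^{g\Phi}_{gx},\qquad
r^\Phi_xr^{\Phi'}_y=0\ \text{ for distinct }x,y\in\Phi\cap\Phi'.
\end{equation}

Finally, we recall property (SI), in the relative form given by \cite[Lemma 4.4]{BBSTWW}. It applies because $A$ is nuclear and $B$ has strict comparison \cite{Ro04}. It states that (\ref{defect}) has a solution in $M$ whenever $e\in J$ and $f\in M$ are positive contractions with $\inf_n\tau(af^n)>0$ for every nonzero $a\in A_+$. If $\bar f$ is a projection, then $\tau(af^n)=\tau(a)\tau(\bar f)$, as $A$ is monotracial. This gives the following.

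\begin{prop}\label{SI}
If $e\in J$ and $f\in M$ are positive contractions and $\bar f$ is a nonzero projection, then there is $s\in M$ with $s^*s=e$ and $fs=s$.
\end{prop}

\section{Covariant relations for order zero maps}\label{relations}

Let $\alpha$ be an action of $G$ on $\D$. We are looking for a unital, equivariant $^*$-homomorphism $\D\to M$. Averaging an arbitrary embedding over F{\o}lner sets would make it equivariant, but would destroy its multiplicativity. We proceed in two steps instead.
\begin{enumerate}
\item[Step 1.] Find an equivariant c.p.c.\ order zero map $\psi:\D\to M$ whose defect lies in $J$.
\item[Step 2.] In a matrix amplification, find an invariant projection $p$ which commutes with $\psi(\D)$, is orthogonal to the defect, and is equivalent to $1$ through an invariant partial isometry. Then compress $\psi$ by $p$.
\end{enumerate}
Call a map as in Step 1 \emph{almost unital}. Given such a map, $\bar\psi:\D\to\bar M$ is a unital $^*$-homomorphism. We write $k=\psi(1)$ and
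\begin{align*}
F&=\{x\in M\cap\psi(\D)'\mid kx=x=xk\},& I&=F\cap J,\\
H&=\{x\in J\mid kx=x=xk\},& \bar F&=\bar M\cap\bar\psi(\D)'.
\end{align*}
These algebras are invariant, and $I\subset H\subset J$. In this section we also allow $\psi$ to be the unital embedding of $\C$. In that case $F=M$ and $I=H=J$, and the proofs are the same or trivial.

\begin{lemma}\label{tracial}
Almost unital maps $\D\to M$ exist for every action $\alpha$. For any almost unital map, $F^G\to\bar F^G$ is surjective and $\bar F^G$ is a $\mathrm{II}_1$ factor.
\end{lemma}

\begin{proof}
Extend $\alpha$ to the weak closure $\R$ of $\D$. Lemma~\ref{ocneanu} gives a unital, equivariant $^*$-homomorphism $\D\to\bar M$. By the Choi--Effros theorem it has a unital completely positive lift $\psi_0:\D\to B_\omega$. Let $C$ be the invariant $\cs$-algebra generated by $\psi_0(\D)$ and $A$. By (\ref{cut}), the map $\psi=(1-e_C)\psi_0$ is equivariant, has order zero and commutes with $A$. Its defect is $e_C\in J$.

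Now let $\psi$ be any almost unital map. Lift a given element of $\bar F^G$ to $x\in B_\omega$, and let $C$ be the invariant $\cs$-algebra generated by $x$, $A$ and $\psi(\D)$. By (\ref{cut}), $(1-e_C)x$ is a lift in $F^G$.

Let $p,q\in\bar F^G$ be projections of equal trace. The commuting copies of $A$ and $\D$ give a $^*$-homomorphism from $A\otimes\D$ to $\R^\omega$. Cutting it by $(p,1-p)$ and by $(q,1-q)$ gives two unital $^*$-homomorphisms on $(A\otimes\D)\oplus(A\otimes\D)$. They induce the same trace, because $A\otimes\D$ is monotracial. As their domain is separable and nuclear, they are unitarily equivalent (a well-known consequence of \cite{Co}). So there is $v\in\bar F$ with $v^*v=p$ and $vv^*=q$.

By Lemma~\ref{ocneanu}, we may regard the projections in (\ref{min}) as elements of $\bar F$ commuting with every $\beta_g(v)$. For a finite set $\Phi\subset G$, identified with $\Phi\times\{1\}$, put
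\[
v_\Phi=\sum_{g\in\Phi}r^\Phi_g\beta_g(v).
\]
Then $v_\Phi^*v_\Phi=p$, $v_\Phi v_\Phi^*=q$ and $\beta_h(v_\Phi)=v_{h\Phi}$. The elements $v_\Phi$ and $v_{h\Phi}$ agree on the event that the minimum over $\Phi\cup h\Phi$ is attained in $\Phi\cap h\Phi$. Hence $\|v_\Phi-v_{h\Phi}\|_2^2\le4|\Phi\triangle h\Phi|/|\Phi|$. By amenability and the $\epsilon$-test, $p$ and $q$ are equivalent in $\bar F^G$.

Lemma~\ref{ocneanu}, with $\delta$ trivial, shows that every projection of the finite von Neumann algebra $\bar F^G$ has subprojections of every smaller trace. If $z\ne0,1$ were a central projection, then $z$ and $1-z$ would have nonzero subprojections of equal trace. These would be equivalent, which is impossible. Thus $\bar F^G$ is a $\mathrm{II}_1$ factor.
\end{proof}

The next lemma ignores the group. It adapts to order zero maps the observation of \cite{FHRT} that a relative commutant of $\D$ closely resembles the whole ultrapower.

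\begin{lemma}\label{retract}
Let $S\subset F$ and $T\subset M$ be separable, and suppose that $k$ is a unit for $T$. Then there is a unitary $u\in M$, commuting with $S$ and $k$, such that $uTu^*\subset F$. Consequently, the inclusion $I\subset H$ induces isomorphisms on $K_0$ and $K_1$.
\end{lemma}

\begin{proof}
Choose a unital $^*$-homomorphism $\theta:\D\to M$ commuting with $S$, $T$ and $\psi(\D)$. Define a $^*$-homomorphism
\[
\Theta:C_0((0,1],\D\otimes\D)\to M,\qquad \Theta(t\otimes a\otimes b)=\psi(a)\theta(b),
\]
and extend it to the unitization. Its image commutes with $S$ and $k$. If $y$ is in the cone and $y(1)=0$, then $\Theta(y)$ annihilates $T$ on both sides, because $1-k$ does. So for all $y$ in the cone and $x\in T$, both $\|\Theta(y)x\|$ and $\|x\Theta(y)\|$ are at most $\|y(1)\|\|x\|$.

Let $Y_n$ be a path of unitaries from $1$ to the unitary $y_n$ of (\ref{flip}), and put $u_n=\Theta(Y_n)$. For $a\in\D$, the element $u_n^*\psi(a)u_n-k\theta(a)$ is the image of a function whose value at $1$ is $y_n^*(a\otimes1)y_n-1\otimes a$. Since $k\theta(a)$ commutes with $T$, it follows that $\|[u_nxu_n^*,\psi(a)]\|\to0$ for $x\in T$. The $\epsilon$-test now provides $u$.

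Such a unitary $u$ is a multiplier of $H$, so $\Ad u$ acts trivially on $K_*(H)$. Any class in $K_*(H)$ comes from a separable subalgebra $T$, and therefore also from $uTu^*\subset I$. This proves surjectivity. If a class in $K_*(I)$ vanishes in $K_*(H)$, then it comes from a separable subalgebra $S\subset I$ and vanishes in $K_*(T)$ for some separable $T$ with $S\subset T\subset H$. The map $\Ad u:T\to I$ extends the inclusion of $S$, so the class is zero.
\end{proof}

We can now solve a covariant version of (\ref{defect}). Write $\HH=\ell^2(X)$, with $G$ acting by translation.

\begin{prop}\label{covariant}
Let $e\in I^G$ and $f\in F^G$ be positive contractions such that $\bar f$ is a nonzero projection.
\begin{enumerate}[(i)]
\item There is an equivariant linear map $s:\HH\to I$ with
\[
s(\xi)^*s(\eta)=\langle\eta,\xi\rangle e\quad\text{and}\quad fs(\xi)=s(\xi)\qquad(\xi,\eta\in\HH).
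\]
\item There are $v_1,v_2,\ldots\in I^G$ with $v_a^*v_b=\delta_{ab}e$ and $fv_a=v_a$ for all $a,b$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $n\in\N$ and a finite symmetric set $\Omega\subset G$ containing $1$, and put $\Phi=\Omega\times\{1,\ldots,n\}$. By Lemma~\ref{ocneanu}, we may regard the projections $r_a=r^\Phi_{(1,a)}$ ($a\le n$) as elements of $\bar F$ commuting with $\bar f$, with $r_a\bar f\ne0$. By (\ref{min}), we have $r_a\beta_g(r_b)=0$ whenever $g\in\Omega$ and $(g,b)\ne(1,a)$.

Lift $r_a\bar f$ to a positive contraction $c_a\in B_\omega$. Let $C$ be the invariant $\cs$-algebra generated by the $c_a$, $f$, $A$ and $\psi(\D)$. By (\ref{cut}), the positive contractions $f_a=(1-e_C)c_a$ lie in $F$ and satisfy
\[
ff_a=f_a,\qquad f_a\beta_g(f_b)=0\qquad(g\in\Omega,\ (g,b)\ne(1,a)).
\]
Proposition~\ref{SI} gives $s_a\in M$ with $s_a^*s_a=e$ and $f_as_a=s_a$. These relations force $s_a\in H$. By Lemma~\ref{retract}, conjugation by a unitary commuting with $e$ and $f_a$ moves $s_a$ into $I$. After this change we have $s_a\in I$ and
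\begin{equation}\label{orbit}
fs_a=s_a,\qquad s_a^*\beta_g(s_b)=\delta_{g,1}\delta_{ab}\,e
\end{equation}
for $g\in\Omega$ and $a,b\le n$. By the $\epsilon$-test, there is a sequence $(s_a)_{a\in\N}$ in $I$ satisfying (\ref{orbit}) for all $g$, $a$ and $b$. Sending the basis vector at $(g,a)$ to $\beta_g(s_a)$ defines the map in (i).

For (ii), apply $s$ to the normalized indicator functions of the sets $\Phi'\times\{a\}$, where $\Phi'\subset G$ is a F{\o}lner set. The resulting elements satisfy the required relations and are almost invariant, so the $\epsilon$-test applies again.
\end{proof}

\begin{remark}
Lift a unital copy of $M_n$ in $\bar M^G$ to a c.p.c.\ order zero map $\varphi:M_n\to M^G$, and take $e=1-\varphi(1)$ and $f=\varphi(e_{11})$. Part (ii) then solves the relations for $Z_{n,n+1}$ in $M^G$. This is the known route to equivariant $\Z$-stability \cite{MS2,Sa19}. Part (i) is what we will need in order to bring in equivariant $KK$-theory.
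\end{remark}

The same relations give cancellation of projections.

\begin{prop}\label{cancel}
Suppose that $k=1$. If $p,q\in F^G$ are projections with $\bar p\ne0$ and $[p]=[q]$ in $K_0(F^G)$, then $p$ and $q$ are Murray--von Neumann equivalent in $F^G$.
\end{prop}

\begin{proof}
For some $n$ there is $W\in M_{1+n}(F^G)$ with $W^*W=p\oplus1_n$ and $WW^*=q\oplus1_n$. The projections $\bar p$ and $\bar q$ are equivalent in the factor $\bar F^G$. Unitaries in a von Neumann algebra are exponentials, and so they lift. After multiplying $W$ by a unitary in the corner of $p\oplus1_n$, we may therefore assume that
\[
W=W_0+j,\qquad W_0=x\oplus1_n,
\]
where $x\in qF^Gp$, the elements $p-x^*x$ and $q-xx^*$ lie in $I^G$, and $j\in M_{1+n}(I^G)$.

By Lemma~\ref{units}, there is a positive contraction $e\in I^G$ which commutes with $x$, $p$ and $q$, and is a unit for $p-x^*x$, $q-xx^*$ and the entries of $j$. Similarly, there is a positive contraction $e'\in I^G$ which commutes with $p$ and is a unit for $e$. Proposition~\ref{covariant}(ii), with $f=p(1-e')$, gives $v_1,\ldots,v_n\in I^G$ such that
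\[
v_a^*v_b=\delta_{ab}e,\qquad pv_a=v_a,\qquad ev_a=0.
\]
In particular $x^*xv_a=v_a$. The rows $R=(e,v_1,\ldots,v_n)$ and $L=(e,xv_1,\ldots,xv_n)$ thus satisfy
\[
xR=LW_0,\qquad x^*L=RW_0^*,\qquad L^*L=R^*R=e^2\oplus e\oplus\cdots\oplus e.
\]
Put $w=x+LjR^*\in F^G$. Then
\begin{align*}
w^*w&=x^*x+R(W_0^*j+j^*W_0+j^*j)R^*=x^*x+e(p-x^*x)e=p,\\
ww^*&=xx^*+L(W_0j^*+jW_0^*+jj^*)L^*=xx^*+e(q-xx^*)e=q.\qedhere
\end{align*}
\end{proof}

\section{$K$-theory of the fixed point algebras}\label{ktheory}

Lemma~\ref{retract} says that commuting with $\psi(\D)$ makes no difference to $K$-theory. We want the same statement for fixed point algebras, but the unitaries in that lemma are not invariant. The idea is to show that $K_*(I^G)\to K_*(H^G)$ is, on separable pieces, a retract of the corresponding map of equivariant $KK$-groups. For a torsion-free group, the latter map can be tested after forgetting the action.

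We need two facts about the category $KK^G$ of separable $G$-$\cs$-algebras.
\begin{enumerate}[(a)]
\item The category $KK^G$ is triangulated and has countable direct sums, and $KK^G(C_0(G),C)\cong K_0(C)$ naturally in $C$. If $G$ is amenable and torsion-free, then a morphism in $KK^G$ is invertible as soon as its image in $KK$ is invertible. See \cite{MN}; the last statement is \cite[Theorem 8.5]{MN} and rests on \cite{HK}.
\item A homotopy invariant, split exact and stable functor from separable $G$-$\cs$-algebras to abelian groups extends to an additive functor on $KK^G$ (see \cite{Th} and \cite[Theorem 6.6]{Me}). Here, \emph{stable} means that the inclusion $C\otimes\KK(\HH_1)\to C\otimes\KK(\HH_1\oplus\HH_2)$ induces an isomorphism for all nonzero separable unitary representations $\HH_1$ and $\HH_2$.
\end{enumerate}
Homotopy invariance in (b) follows from the other two conditions. To see this, tensor a given algebra with algebras carrying the trivial action, and apply Higson's theorem \cite[Theorem 3.2.2]{Hi}.

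\begin{thm}\label{whitehead}
Suppose that $G$ is torsion-free, and let $\psi:\D\to M$ be almost unital. Then the inclusion $F^G\subset M^G$ induces isomorphisms on $K_0$ and $K_1$.
\end{thm}

\begin{proof}
Put $\Sigma_0=\C$ and $\Sigma_1=C_0(\mathbb R)$, with trivial actions, and let $b_i$ be the standard generator of $K_i(\Sigma_i)$.

\begin{claim}\label{BC}
If an equivariant $^*$-homomorphism $C_1\to C_2$ of separable algebras induces isomorphisms on $K_0$ and $K_1$, then it induces isomorphisms $KK^G(\Sigma_i,C_1)\to KK^G(\Sigma_i,C_2)$ for $i=0,1$.
\end{claim}

\begin{claimproof}
Let $\mathcal L$ be the localizing subcategory of $KK^G$ generated by $C_0(G)$. We first show that $\C\in\mathcal L$, by the usual cellular approximation.

Let $P_0=C_0(G)\to\C$ correspond to $1\in K_0(\C)$. Suppose that $P_n\to\C$ has been defined. Take a countable direct sum $Q_n$ of copies of $C_0(G)$ and its suspension, with one copy for each element of the kernel of $K_*(P_n)\to K_*(\C)$, and let $Q_n\to P_n$ be the resulting morphism. The composite $Q_n\to\C$ is zero. So $P_n\to\C$ factors through the cone $P_{n+1}$ of $Q_n\to P_n$, and the kernel dies in $K_*(P_{n+1})$.

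The homotopy colimit $P\in\mathcal L$ of the $P_n$ therefore has a morphism to $\C$ which is an isomorphism on $K$-theory. Without its action, $P$ belongs to the bootstrap class, so this morphism is a $KK$-equivalence. By (a), it is a $KK^G$-equivalence.

The mapping cone $N$ of $C_1\to C_2$ has $KK^G_*(C_0(G),N)=K_*(N)=0$. The objects $Q$ with $KK^G_*(Q,N)=0$ form a localizing subcategory, which thus contains $\C$. The claim follows from the Puppe sequence.
\end{claimproof}

For a separable $G$-$\cs$-algebra $C$, define
\[
L_i(C)=K_i\big(((C\otimes\KK(\HH))_\infty)^G\big).
\]
(This is modelled on equivariant $E$-theory \cite{GHT}.) Fix a F{\o}lner sequence $(\Phi_n)$, and let $\xi_n\in\HH$ be the normalized indicator function of $\Phi_n\times\{1\}$. The projections onto $\C\xi_n$ define an invariant projection $q\in\KK(\HH)_\infty$. So $c\mapsto c\otimes q$ induces a natural map $\kappa:K_i(C^G)\to L_i(C)$. There is also the canonical natural map
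\[
\mu:K_i(C^G)=KK(\Sigma_i,C^G)\to KK^G(\Sigma_i,C).
\]

\begin{claim}\label{factor}
There is a natural map $\nu:KK^G(\Sigma_i,C)\to L_i(C)$ with $\nu\circ\mu=\kappa$.
\end{claim}

\begin{claimproof}
Tensoring with $\KK(\HH)$, forming the sequence algebra and taking fixed points all preserve equivariantly split extensions. Hence $L_i$ is split exact. By Fell's absorption principle, $\HH_1\otimes\HH$ and $(\HH_1\oplus\HH_2)\otimes\HH$ are both equivalent to $\HH$. Under these identifications, the inclusion in (b) becomes conjugation by an invariant isometry on $\HH$. This isometry is a multiplier of $((C\otimes\KK(\HH))_\infty)^G$, so conjugation by it acts trivially on $K$-theory. Hence $L_i$ is stable.

By (b), $L_i$ extends to $KK^G$, and we set $\nu(y)=L_i(y)(\kappa(b_i))$. It remains to compare $\nu\circ\mu$ with $\kappa$. By naturality for $C^G\subset C$, we may assume that the action on $C$ is trivial. By split exactness and stability, we may pass to matrix algebras over the unitization of $C$. Every class is then a difference of classes $\phi_*(b_i)$, where $\phi$ is a $^*$-homomorphism defined on $\Sigma_i$. For these, $\nu(\mu(\phi_*b_i))=L_i(\phi)(\kappa(b_i))=\kappa(\phi_*b_i)$.
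\end{claimproof}

\begin{claim}\label{core}
The inclusion $\iota:I\to H$ induces isomorphisms $K_i(I^G)\to K_i(H^G)$.
\end{claim}

\begin{claimproof}
Call a pair of separable, invariant $\cs$-subalgebras $I_0\subset I$ and $H_0\subset H$ \emph{good} if $I_0\subset H_0$ and $K_*(I_0)\to K_*(H_0)$ is bijective. Any separable subsets of $I$ and $H$ are contained in a good pair. Indeed, by Lemma~\ref{retract} and continuity of $K$-theory, a separable invariant pair can be enlarged so that the countably many elements of the cokernel acquire preimages and those of the kernel die. Repeat this countably often and take closures of the unions.

Fix a good pair. By Lemma~\ref{units}, there is a positive contraction $e\in I^G$ which is a unit for $H_0$. Let $s:\HH\to I$ be given by Proposition~\ref{covariant}(i), where $f\in F^G$ is a positive contraction lifting $1$. Write $s_x$ for the image of the basis vector at $x\in X$. The formula
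\[
\rho(c\otimes e_{xy})=s_xcs_y^*\qquad(c\in H_0,\ x,y\in X)
\]
defines an equivariant $^*$-homomorphism $\rho:H_0\otimes\KK(\HH)\to H$, which maps $I_0\otimes\KK(\HH)$ into $I$. We obtain maps
\[
\rho_*:L_i(I_0)\to K_i((I_\infty)^G)\quad\text{and}\quad\rho_*:L_i(H_0)\to K_i((H_\infty)^G)
\]
that commute with $\iota_*$. The sequence $(s(\xi_n))$ defines a contraction $v\in(I_\infty)^G$ with $v^*v=e$, and $\rho$ sends $c\otimes q$ to $vcv^*$. A unitary dilation of $v$ conjugates $c\oplus0$ to $vcv^*\oplus0$ for all $c\in H_0$. It follows from Claim~\ref{factor} that, for both $I_0$ and $H_0$,
\begin{equation}\label{canonical}
\rho_*\circ\nu\circ\mu=\rho_*\circ\kappa\ \text{ is induced by the inclusion as constant sequences.}
\end{equation}

To return from sequences, we use the following. If the algebra $C$ in Lemma~\ref{reindex} contains $\psi(\D)$, then $\Lambda$ maps $C\cap I_\infty$ into $I$ and $C\cap H_\infty$ into $H$. This is because $I$ and $H$ are defined within $J$ by relations involving only $\psi(\D)$.

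For injectivity, let $x\in K_i(I^G)$ satisfy $\iota_*x=0$. Choose a good pair such that $x$ comes from some $x_0\in K_i(I_0^G)$ which vanishes in $K_i(H_0^G)$. Then $\iota_*\mu(x_0)=0$, so $\mu(x_0)=0$ by Claim~\ref{BC}. By (\ref{canonical}), $x_0$ vanishes in $K_i((I_\infty)^G)$. It therefore already vanishes in $K_i((C\cap I_\infty)^G)$ for some separable, invariant $C\subset M_\infty$ containing $I_0$ and $\psi(\D)$. Applying $\Lambda$ gives $x=0$.

For surjectivity, let $x\in K_i(H^G)$, and choose a good pair such that $x$ comes from some $x_0\in K_i(H_0^G)$. By Claim~\ref{BC}, $\mu(x_0)=\iota_*y$ for some $y\in KK^G(\Sigma_i,I_0)$. By (\ref{canonical}), the image of $x_0$ in $K_i((H_\infty)^G)$ is $\iota_*\rho_*\nu(y)$. Choose a separable, invariant $C\subset M_\infty$ containing $H_0$ and $\psi(\D)$. If $C$ is large enough, then $\rho_*\nu(y)$ comes from some $z\in K_i((C\cap I_\infty)^G)$, and $z$ and $x_0$ have the same image in $K_i((C\cap H_\infty)^G)$. Applying $\Lambda$ gives $x=\iota_*\Lambda_*z$.
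\end{claimproof}

Next, $H^G$ is a hereditary subalgebra of $J^G$, and we check that it is full. Let $e\in J^G$ be a positive contraction. Proposition~\ref{covariant}(ii), for the unital embedding of $\C$ and with $f=k$, gives $v\in J^G$ with $v^*v=e$ and $kv=v$. Then $vv^*\in H^G$ and $e^2=v^*(vv^*)v$. So $H^G\subset J^G$ induces isomorphisms on $K$-theory, by Brown's theorem \cite{Br} and passage to the limit over separable subalgebras. By Claim~\ref{core}, the same is true of $I^G\subset J^G$.

Finally, Lemma~\ref{tracial} gives a commutative diagram with exact rows
\[
\begin{array}{ccccccccc}
0&\to&I^G&\to&F^G&\to&\bar F^G&\to&0\\
&&\downarrow&&\downarrow&&\downarrow&&\\
0&\to&J^G&\to&M^G&\to&\bar M^G&\to&0.
\end{array}
\]
The right-hand map is a unital inclusion of $\mathrm{II}_1$ factors, so it is an isomorphism on $K_0=\mathbb R$ and on $K_1=0$. The five lemma completes the proof.
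\end{proof}

\section{Uniqueness of strongly outer actions}\label{actions}

We are now in a position to carry out Step 2.

\begin{thm}\label{embedding}
Suppose that $G$ is torsion-free, and let $\alpha$ be any action of $G$ on $\D$. Then there is a unital, equivariant $^*$-homomorphism $(\D,\alpha)\to(M,\beta)$, and any two such maps are conjugate by a unitary in $M^G$.
\end{thm}

\begin{proof}
For existence, let $\psi$ be almost unital (Lemma~\ref{tracial}). If $k=1$, then $\psi$ is already a $^*$-homomorphism. Otherwise $1\notin F$, and $F^G+\C1$ is the unitization of $F^G$. By Theorem~\ref{whitehead}, there is a projection $P\in M_N(F^G+\C1)$, with scalar part $P_0\in M_N$, such that $[P]-[P_0]=[1]$ in $K_0(M^G)$.

The trace of $\bar P$ is strictly larger than that of $P_0$. So the factor $M_N(\bar F^G)$ contains a partial isometry $\bar y$ with $\bar y^*\bar y=P_0$ and $\bar y\bar y^*\lneq\bar P$. Lift $\bar y-P_0$ to $y'\in M_N(F^G)$, and put $y=P(P_0+y')P_0$. Multiplying $y$ on the right by $\max(1,y^*y)^{-1/2}$, we may assume that $y$ is a contraction. It still lifts $\bar y$, has scalar part $P_0$ and satisfies $y=PyP_0$. Thus
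\[
e=P_0-y^*y\in M_N(I^G)\quad\text{and}\quad f=P-yy^*\in M_N(F^G)
\]
are positive contractions, and $\bar f$ is a nonzero projection.

We transport $e$ underneath $f$. Proposition~\ref{covariant}(ii), applied to $1_N\otimes\psi$, gives $v\in M_N(I^G)$ with $v^*v=e$ and $fv=v$. Since $1-f=(1-P)+yy^*$, we have $Pv=v$ and $y^*v=0$. Hence $V=y+v$ satisfies $V^*V=P_0$ and $PV=V$. It follows that
\[
p=P-VV^*
\]
is a projection in $M_N(F^G)$ whose class in $K_0(M^G)$ is $[1]$.

By Proposition~\ref{cancel}, applied to the unital embedding of $\C$ in $M_N(M)$, there is a column $W$ with entries in $M^G$ such that $W^*W=1$ and $WW^*=p$. Define
\[
\phi(a)=W^*(1_N\otimes\psi(a))W\qquad(a\in\D).
\]
This map is equivariant. It is unital and multiplicative because $p$ commutes with $1_N\otimes\psi(\D)$ and $(1_N\otimes k)p=p$.

For uniqueness, let $\phi_1$ and $\phi_2$ be unital and equivariant. Form the algebra $F$ for $\psi=\phi_1\oplus\phi_2:\D\to M_2(M)$. The matrix units $e_{11}$ and $e_{22}$ lie in $F^G$ and are equivalent in $M_2(M^G)$. By Theorem~\ref{whitehead} they have the same class in $K_0(F^G)$, so by Proposition~\ref{cancel} they are equivalent in $F^G$. A partial isometry from $e_{11}$ to $e_{22}$ has the form $e_{21}\otimes u$ for a unitary $u\in M^G$. It commutes with $\psi(\D)$, which means that $u\phi_1(\cdot)u^*=\phi_2$.
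\end{proof}

\begin{thm}\label{main}
Let $G$ be a countable, torsion-free, amenable group, and let $\D$ be a finite strongly self-absorbing $\cs$-algebra.
\begin{enumerate}[(i)]
\item Any two strongly outer actions of $G$ on $\D$ are cocycle conjugate.
\item Let $\beta$ be a strongly outer action of $G$ on a unital, separable, simple, nuclear, $\D$-stable $\cs$-algebra $B$ with a unique tracial state. Then $\beta\simeq\beta\otimes\alpha$ for every action $\alpha$ of $G$ on $\D$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\beta$ be as in (ii), and let $\gamma$ be a strongly outer action on $\D$. We first show that $\beta\simeq\beta\otimes\gamma$, following \cite{Sz18}.

The action $\gamma\otimes\gamma$ is strongly outer. Apply the uniqueness part of Theorem~\ref{embedding}, with $A=\C1$, to the two factor embeddings of $\D$ in $(\D\otimes\D)_\omega$. We obtain unitaries $u_n\in\D\otimes\D$ such that
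\[
u_n^*(1\otimes d)u_n\to d\otimes1\quad\text{and}\quad\|(\gamma\otimes\gamma)_g(u_n)-u_n\|\to0\qquad(d\in\D,\ g\in G).
\]
The existence part, with $A=B$, gives a unital, equivariant $\theta:(\D,\gamma)\to(B_\omega\cap B',\beta)$. Write $\sigma=\beta\otimes\gamma$. Then $\Theta(a\otimes d)=\theta(a)\otimes d$ defines a unital, equivariant $^*$-homomorphism from $\D\otimes\D$ to $(B\otimes\D)_\omega\cap(B\otimes1)'$, and
\[
\Theta(u_n)^*(b\otimes d)\Theta(u_n)\to b\theta(d)\otimes1\qquad(b\in B,\ d\in\D).
\]
Lift each $\Theta(u_n)$ to a sequence of unitaries. We see that for all finite sets $S\subset B$, $T\subset B\otimes\D$ and $\Omega\subset G$, and all $\epsilon>0$, there is a unitary $z\in B\otimes\D$ with
\[
\|[z,b\otimes1]\|<\epsilon,\qquad\operatorname{dist}(z^*cz,B\otimes1)<\epsilon,\qquad\|\sigma_g(z)-z\|<\epsilon
\]
for $b\in S$, $c\in T$ and $g\in\Omega$.

The first two conditions are the hypotheses of the one-sided intertwining argument \cite[Proposition 2.3.5]{Ro02}. That argument chooses such unitaries $z_1,z_2,\ldots$ one at a time so that, with $Z_n=z_1\cdots z_n$, the limit $\Psi(b)=\lim_nZ_n(b\otimes1)Z_n^*$ exists and defines an isomorphism $B\to B\otimes\D$. By the third condition, we can also arrange that $\sum_n\|\sigma_g(z_n)-z_n\|<\infty$ for every $g$. The limits $w_g=\lim_nZ_n\sigma_g(Z_n)^*$ then exist. They form a $\sigma$-cocycle, and $\Psi\circ\beta_g=\Ad w_g\circ\sigma_g\circ\Psi$. Thus $\beta\simeq\beta\otimes\gamma$.

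If $\gamma$ and $\gamma'$ are both strongly outer actions on $\D$, it follows that $\gamma\simeq\gamma\otimes\gamma'\simeq\gamma'$. This proves (i).

For (ii), let $\gamma$ be the Bernoulli shift on $\bigotimes_G\D\cong\D$, which is strongly outer. So is $\gamma\otimes\alpha$, and hence $\gamma\otimes\alpha\simeq\gamma$ by (i). Therefore
\[
\beta\simeq\beta\otimes\gamma\simeq\beta\otimes\gamma\otimes\alpha\simeq\beta\otimes\alpha.\qedhere
\]
\end{proof}

\begin{corollary}
Every strongly outer action of a countable, torsion-free, amenable group on a strongly self-absorbing $\cs$-algebra is cocycle conjugate to the Bernoulli shift.
\end{corollary}

\begin{proof}
The finite case is Theorem~\ref{main}(i), and the purely infinite case is proved in \cite[Section 6]{GS}.
\end{proof}

\section{Outlook}\label{outlook}

\subsection{} The absence of torsion entered the argument only through Claim~\ref{BC}. For a general amenable group, \cite{HK} instead reduces matters to the finite subgroups. This suggests a local-to-global principle, which we have not proved. Let $\gamma$ be a strongly self-absorbing action on $\D$ in the sense of \cite{Sz18}, and let $\beta$ be as in Theorem~\ref{main}(ii), but allow $G$ to have torsion. If $\beta$ absorbs $\gamma$ after restriction to each finite subgroup, does $\beta$ absorb $\gamma$?

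\subsection{} Uniqueness of the trace on $B$ allowed us to use Ocneanu's theorem and to work with $\mathrm{II}_1$ factors. It would be interesting to extend Theorem~\ref{main}(ii) to arbitrary trace simplices. The proof of Claim~\ref{core} uses traces only through the results of Sections~\ref{prelim} and~\ref{relations}. We therefore expect the main difficulty to lie in finding versions of Lemmas~\ref{ocneanu} and~\ref{tracial} that hold uniformly over all traces.

\end{document}
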